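\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\stepheader}[1]{\medskip\noindent\textbf{#1}.}

\title{Outermost apparent horizons with prescribed singular sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\geq 8$ and every nonempty compact set $K\subset\R^{n-8}$, we find a smooth, scalar flat, asymptotically Euclidean metric on $\R^n$ whose outermost apparent horizon is singular precisely along $K$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In initial data for the Einstein equations, a black hole is detected by its outermost apparent horizon. Time symmetric data for an isolated system consist of an asymptotically Euclidean Riemannian manifold. Its scalar curvature is nonnegative if the dominant energy condition holds, and zero in vacuum. Up to dimension seven the horizon is a smooth minimal hypersurface, and much of what is known about it rests on this fact. From dimension eight on, minimal hypersurfaces can be singular. A horizon, however, must be outermost, and it lies in a manifold which obeys a curvature condition. This leads to the question studied here: Must the outermost apparent horizon of a smooth asymptotically Euclidean manifold with nonnegative, or zero, scalar curvature be smooth?

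We show that the answer is no in every dimension $n\geq 8$, even in vacuum, and that for $n\geq 9$ the singular set can be a fractal.

\subsection*{Regularity of outermost apparent horizons}

All metrics in this paper are smooth. We write $\delta$ for the Euclidean metric and $R_g$ for the scalar curvature of $g$. A metric $g$ on $\R^n$ is \emph{asymptotically Euclidean} if
\[
|g-\delta|+|X|\,|\partial g|+|X|^2|\partial^2g|=O(|X|^{2-n})
\]
as $|X|\to\infty$. Mean curvature is the divergence of the unit normal. For the boundary of a domain we use the outward normal, and for a level set we use the direction of the gradient. A compact domain with smooth boundary is \emph{weakly outer trapped} if its boundary has mean curvature $H\leq 0$. The union of all such domains is the \emph{trapped region} $\T(g)$, and $\partial\T(g)$ is the \emph{outermost apparent horizon}. A point of the horizon is \emph{singular} if the horizon is not a smooth hypersurface near it.

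There are no singular points when $3\leq n\leq 7$, by work of Huisken and Ilmanen \cite{HI}, Andersson and Metzger \cite{AM}, and Eichmair \cite{Eichmair}. Their possible presence in higher dimensions is one reason why the Riemannian Penrose inequality of Bray and Lee \cite{BrayLee} is restricted to $n\leq 7$. Bi and Zhu \cite{BiZhu} recently removed this restriction with a proof that allows singular horizons. On the other hand, He, Shi and Yu \cite{HSY} have found rigid situations in which nonnegative scalar curvature forces an area minimizing hypersurface to be smooth. The horizons of Dahl and Larsson \cite{DL}, which are tubes around arbitrary compact submanifolds of codimension at least three, are also smooth in all dimensions.

Singular area minimizing hypersurfaces are well known. The first was the Simons cone
\[
\mathbf C=\{(x,\xi)\in\R^4\times\R^4 : |x|=|\xi|\},
\]
shown to be minimizing by Bombieri, De Giorgi and Giusti \cite{BDG}. Smale \cite{Smale} found compact examples with isolated singularities. Simon \cite{Simon} constructed noncompact stable minimal hypersurfaces, for nearly Euclidean metrics on $\R^n$, whose singular set is any closed subset of $\R^{n-8}$, and Liu \cite{Liu} proved that these are area minimizing. These constructions do not give outermost horizons, and those which change the metric do not control the sign of its scalar curvature. We know of no earlier example of a singular outermost apparent horizon for a smooth metric with nonnegative scalar curvature.

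\subsection*{Statement of results}

Our main result reads as follows. For $n=8$ the set $K$ is a single point.

\begin{thm}\label{thm:main}
Let $n\geq 8$ and let $K\subset\R^{n-8}$ be compact and nonempty. There is an asymptotically Euclidean metric on $\R^n=\R^8\times\R^{n-8}$ with zero scalar curvature whose outermost apparent horizon $\Sigma$ has singular set $\{0\}\times K$. Away from this set $\Sigma$ is a smooth minimal hypersurface, and at each point of this set its tangent cone is $\mathbf C\times\R^{n-8}$.
\end{thm}

The curvature condition comes from a second theorem, which says that scalar curvature places no restriction on rotationally symmetric trapped regions. Write
\[
X=(z,\xi)\in\R^m\times\R^{k+1}=\R^n,\qquad b=|\xi|.
\]
We call $A=\{b=0\}$ the \emph{axis}. A function, set or metric is called \emph{symmetric} if it is invariant under the action of $O(k+1)$ on $\xi$.

\begin{thm}\label{thm:transfer}
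Let $m\geq 1$ and $k\geq 2$. Let $g_0$ be any symmetric metric on $\R^n$ which equals $\delta$ outside a compact set. Then there is an asymptotically Euclidean metric $g$ on $\R^n$ with $R_g\geq 0$ and $\T(g)=\T(g_0)$. If $k=3$, then $g$ can be chosen with $R_g=0$.

Moreover, within a ball containing the closure of the trapped region, every symmetric hypersurface has the same area in $g$ as in $g_0$, and its mean curvatures in the two metrics differ by a positive factor.
\end{thm}

The proof builds on the main idea of Dahl and Larsson \cite{DL}. The geometry near a submanifold of codimension at least three can be changed by a definite amount on a scale $\epsilon$, without creating negative scalar curvature, in such a way that the change disappears away from the submanifold as $\epsilon\to 0$. Families of hypersurfaces with positive mean curvature then confine the horizon. In \cite{DL} the change is a conformal factor, and its role is to create a horizon. We apply the idea to a disk in the axis, but use a deformation which does not affect the area of any symmetric hypersurface. It therefore neither creates nor moves horizons, and only supplies scalar curvature, enough to compensate for a copy of $g_0$ of size $\epsilon$. For $k=3$ the excess is then removed by letting the shape of the orbits oscillate. To prove Theorem~\ref{thm:main} it remains to turn a piece of Simon's hypersurface into the horizon of some symmetric metric $g_0$, with no regard to curvature.

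Here are some examples given by Theorem~\ref{thm:main}.

\begin{itemize}
\item Isolated singularities: If $K$ is a point, we get a vacuum horizon with exactly one singular point. So the bound $n\leq 7$ in the regularity theory for horizons is sharp, even for time symmetric vacuum data on $\R^n$.
\item Fractal singular sets: For $n\geq 9$ the singular set can have any Hausdorff dimension in $[0,n-8]$. It can also be a Cantor set of positive $(n-8)$-dimensional measure. The dimension $n-8$ is the largest possible for the singular set of an area minimizing hypersurface \cite{Federer}.
\item Horizons of infinite topological type: Let $n\geq 9$ and let $K$ consist of a convergent sequence of distinct points and its limit. In our construction the open region inside $\Sigma$ deformation retracts onto an open $(n-4)$-ball with $K$ removed. By Alexander duality, the \v Cech cohomology group $\check H^4(\Sigma)$ is not finitely generated. Hence $\Sigma$ is not homotopy equivalent to any closed manifold.
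\end{itemize}

Theorem~\ref{thm:transfer} also shows that every horizon, whatever its singularities, becomes a vacuum horizon after multiplication by a sphere.

\begin{cor}\label{cor:product}
Let $d\geq 3$ and let $\gamma$ be any asymptotically Euclidean metric on $\R^d$. There are a ball $D\subset\R^d$ containing the closure of $\T(\gamma)$, an embedding $D\times S^3\to\R^{d+3}$, and a scalar flat asymptotically Euclidean metric on $\R^{d+3}$ whose trapped region is the image of $\T(\gamma)\times S^3$.
\end{cor}

\subsection*{Overview of the paper}

Section~\ref{sec:domains} shows that symmetric domains suffice to determine the trapped region.

Section~\ref{sec:deformations} introduces the area preserving deformations. Their effect on scalar curvature turns out to be of first order.

Section~\ref{sec:concentration} uses them to obtain nonnegative scalar curvature on a large ball. In Section~\ref{sec:vacuum} we make the scalar curvature vanish and attach an end, which proves Theorem~\ref{thm:transfer}.

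Section~\ref{sec:barriers} constructs barriers on both sides of Simon's hypersurface near its singular set. In Section~\ref{sec:proof} we extend them to all of $\R^n$ and deduce Theorem~\ref{thm:main} and Corollary~\ref{cor:product}.

\section{Trapped domains and their symmetrization}\label{sec:domains}

This section contains two facts about the trapped region of a metric on $\R^n$. The first is the usual comparison principle.

\begin{lem}\label{lem:comparison}
Let $\Omega$ be weakly outer trapped and let $F$ be a $C^2$ function. Then $F|_\Omega$ does not attain its maximum at a point where $dF\neq 0$ and the level set of $F$ has positive mean curvature.
\end{lem}

\begin{proof}
Such a point would lie on $\partial\Omega$, and $\partial\Omega$ would touch the level set from the inside. Its mean curvature there would be at least that of the level set.
\end{proof}

The second uses functions whose Hessian has positive trace on all hyperplanes, a standard tool for mean convexity; see for example Harvey and Lawson \cite{HL}.

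\begin{lem}\label{lem:symmetrization}
Let a compact connected Lie group $G$ act isometrically on $(\R^n,g)$. Then $\T(g)$ is the union of the $G$-invariant weakly outer trapped domains.
\end{lem}

\begin{proof}
Let $\Omega$ be a connected weakly outer trapped domain. We must find an invariant one containing it. After adding the bounded components of its complement, we may assume that $\partial\Omega$ is connected. We may also assume that $\Omega$ is not invariant.

We first enlarge $\Omega$ so that $H<0$. If $H\not\equiv 0$, mean curvature flow for a short time does this, by the strong maximum principle. Suppose that $H\equiv 0$. Some Killing field of the action is not everywhere tangent to $\partial\Omega$. Its normal component is a nonzero Jacobi field with integral zero, so the first eigenvalue of the stability operator is negative. Moving outward along a first eigenfunction gives $H<0$.

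Let $s$ be a smooth function which is positive exactly in the interior of $\Omega$, is constant outside a compact set, and equals the signed distance near $\partial\Omega$. Choose $\tau>0$ so small that $\{|s|\leq\tau\}$ is a compact collar on which $\nabla^2s$ has positive trace on the hyperplanes $\ker ds$. By compactness there is a $c_0>0$ such that, for all large $\Lambda$,
\[
\tr_\Pi\nabla^2e^{\Lambda s}=\Lambda e^{\Lambda s}\left(\tr_\Pi\nabla^2s+\Lambda\,\big|ds|_\Pi\big|^2\right)\geq c_0\Lambda e^{\Lambda s}
\]
for every tangent hyperplane $\Pi$ at a point of the collar. Using the normalized Haar measure, set
\[
f(X)=\int_Ge^{\Lambda s(\gamma X)}\,d\gamma,\qquad \bar s(X)=\max_{\gamma\in G}s(\gamma X).
\]
Then $\Lambda^{-1}\log f\to\bar s$ uniformly as $\Lambda\to\infty$. Where $|\bar s|\leq\tau/2$ we therefore have
\[
\tr_\Pi\nabla^2f\geq\Lambda\left(c_0f-Ce^{-\Lambda\tau}\right)>0
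\]
for large $\Lambda$. Take $t\in(-\tau/3,-\tau/4)$ such that $e^{\Lambda t}$ is a regular value of $f$. For large $\Lambda$, the set $\{f\geq e^{\Lambda t}\}$ is an invariant compact domain containing $\Omega$, with boundary in $\{|\bar s|\leq\tau/2\}$. Its outward normal is $-\nabla f/|\nabla f|$, so its boundary has negative mean curvature.
\end{proof}

\section{Area preserving deformations and their scalar curvature}\label{sec:deformations}

Here we define the deformations used in the rest of the paper and compute their curvature. Let $m\geq 1$ and $k\geq 2$. Off the axis, a symmetric metric has the form
\[
g=h+B^2g_{S^k},
\]
where $h$ is a metric and $B$ a positive function on the orbit space $\{(z,b):b>0\}$. We call $B$ the \emph{orbit radius}.

A smooth symmetric function is a smooth function of $(z,b^2)$, so it is divisible by $b^2$ if it vanishes on the axis. This applies to $kB^2$, which is the sum of the squared lengths of the fields $\xi_i\partial_{\xi_j}-\xi_j\partial_{\xi_i}$ with $i<j$. Hence $B/b$ extends to a smooth positive function on $\R^n$.

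Put $c=m/(n-1)\in(0,1)$, so that
\begin{equation}\label{eq:c}
m(1-c)=kc.
\end{equation}
For a smooth symmetric function $\psi$ which vanishes on the axis, let
\[
g[\psi]=e^{2(1-c)\psi}h+e^{-2c\psi}B^2g_{S^k}.
\]
This equals $e^{2(1-c)\psi}\big(g+(e^{-2\psi}-1)B^2g_{S^k}\big)$. Since $(e^{-2\psi}-1)B^2/b^4$ is smooth and $b^4g_{S^k}=|\xi|^2|d\xi|^2-(\xi\cdot d\xi)^2$, it is a smooth symmetric metric on $\R^n$.

When $k=3$ we also change the shape of the orbits. Identify $S^3$ with the group $SU(2)$ of unit quaternions, and let $\sigma_1,\sigma_2,\sigma_3$ be a left invariant orthonormal coframe. For $\beta,\theta\in\R$ let
\[
\gamma_{\beta,\theta}=e^{2\beta}(\cos\theta\,\sigma_1+\sin\theta\,\sigma_2)^2+e^{-2\beta}(\cos\theta\,\sigma_2-\sin\theta\,\sigma_1)^2+\sigma_3^2.
\]
This metric has the same volume form as $g_{S^3}=\gamma_{0,\theta}$. Changing $\theta$ amounts to applying an automorphism of the group, so the scalar curvature of $\gamma_{\beta,\theta}$ is a smooth function $\mathfrak r(\beta)$ of $\beta$ alone, with $\mathfrak r(0)=6$. For symmetric functions $\beta$ and $\theta$ which are smooth off the axis, with $\beta=0$ near the axis, let
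\[
g[\psi,\beta,\theta]=e^{2(1-c)\psi}h+e^{-2c\psi}B^2\gamma_{\beta,\theta}.
\]
This smooth metric is invariant under $SU(2)$, whose orbits are the same as those of $O(4)$. For $k\neq 3$ we allow only $\beta=0$, and we put $g[\psi,0,\theta]=g[\psi]$ and $\mathfrak r(0)=k(k-1)$. Note that $(g[\psi])[\psi',\beta,\theta]=g[\psi+\psi',\beta,\theta]$.

\begin{lem}\label{lem:area}
A symmetric $C^2$ hypersurface has the same area in $g'=g[\psi,\beta,\theta]$ as in $g$, and $H_{g'}=e^{-(1-c)\psi}H_g$.
\end{lem}

\begin{proof}
By continuity it suffices to work off the axis, where the hypersurface is locally a level set of a symmetric function. The unit normals of the level sets satisfy $\nu'=e^{-(1-c)\psi}\nu$. By \eqref{eq:c} the volume forms satisfy $dV'=e^{(1-c)\psi}dV$. Hence $\iota_{\nu'}dV'=\iota_\nu dV$. This form restricts to the area form, and its exterior derivative is $H_{g'}\,dV'=H_g\,dV$.
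\end{proof}

In other words, these deformations fix the metric of Hsiang and Lawson \cite{HsiangLawson} on the orbit space. The next formula is a form of Kaluza--Klein reduction. What matters for us is that it contains no second derivatives of $\psi$, $\beta$ or $\theta$.

\begin{lem}\label{lem:curvature}
The scalar curvature of $g'=g[\psi,\beta,\theta]$ satisfies
\begin{equation}\label{eq:curvature}
\begin{split}
e^{2(1-c)\psi}R_{g'}={}&R_g+B^{-2}\left(\mathfrak r(\beta)e^{2\psi}-k(k-1)\right)\\
&+2k\langle d\log B,d\psi\rangle-kc\,|d\psi|^2-\mathcal E,
\end{split}
\end{equation}
where $\mathcal E=2|d\beta|^2+2\sinh^2(2\beta)\,|d\theta|^2$ and all inner products are taken in $g$.
\end{lem}

\begin{proof}
Let $\gamma$ be a family of homogeneous metrics on the fiber, parametrized by the base, whose volume form is a function $W$ on the base times a fixed volume form. The formula for the scalar curvature of a Riemannian submersion \cite[Corollary 9.37]{Besse} gives
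\[
R_{h+\gamma}=R_h+R_\gamma-2\Delta_h\log W-|d\log W|_h^2-\tfrac14h^{ij}\tr\left(\gamma^{-1}\partial_i\gamma\,\gamma^{-1}\partial_j\gamma\right).
\]
In an orthonormal frame diagonalizing $\gamma_{\beta,\theta}$, the differential of $\gamma_{\beta,\theta}$ has diagonal entries $2d\beta$, $-2d\beta$, $0$. Its only other nonzero entries are two copies of $2\sinh(2\beta)\,d\theta$. So for $\gamma=e^{2w}\gamma_{\beta,\theta}$,
\[
R_{h+\gamma}=R_h+e^{-2w}\mathfrak r(\beta)-2k\Delta_hw-k(k+1)|dw|_h^2-\mathcal E.
\]
We apply this with $e^{2f}h$ in place of $h$, where $f=(1-c)\psi$, and with $w=\log B-c\psi$. The base has dimension $m+1$, so
\begin{align*}
e^{2f}R_{e^{2f}h}&=R_h-2m\Delta_hf-m(m-1)|df|^2,\\
e^{2f}\Delta_{e^{2f}h}w&=\Delta_hw+(m-1)\langle df,dw\rangle.
\end{align*}
By \eqref{eq:c}, the resulting coefficients of $\Delta_h\psi$, $\langle d\log B,d\psi\rangle$ and $|d\psi|^2$ are
\begin{gather*}
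-2m(1-c)+2kc=0,\qquad -2k(m-1)(1-c)+2k(k+1)c=2k,\\
-m(m-1)(1-c)^2+2k(m-1)(1-c)c-k(k+1)c^2=-kc.
\end{gather*}
The remaining terms are those in \eqref{eq:curvature}.
\end{proof}

\section{Concentration of scalar curvature along the axis}\label{sec:concentration}

Let $g_0$ be as in Theorem~\ref{thm:transfer}. We now deform it so that its scalar curvature is nonnegative on a large ball. As in the work of Lawson and Yau \cite{LY}, the positivity comes from shrinking the orbits. This is not possible on the axis itself, where $\psi$ must vanish, so we treat a neighborhood of the axis first.

\begin{lem}\label{lem:axis}
There is a compactly supported smooth symmetric function $\psi_1$, vanishing on the axis, such that $g_1=g_0[\psi_1]$ is scalar flat on $\{b\leq b_0\}$ for some $b_0>0$, and such that the orbit radius $B_1$ of $g_1$ satisfies $b\,\partial_b\log B_1\geq 1/2$.
\end{lem}

\begin{proof}
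\stepheader{Step 1: The characteristic vector field}
Let $B$ be the orbit radius of $g_0$. By \eqref{eq:curvature}, the metric $g_0[\psi]$ is scalar flat if $\mathcal F(X,\psi,d\psi)=0$, where
\[
\mathcal F(X,\psi,p)=B^2R_{g_0}+k(k-1)(e^{2\psi}-1)+k\langle d(B^2),p\rangle-kcB^2|p|^2.
\]
This is a smooth function on the space of $1$-jets. The contact form $\vartheta=d\psi-p\cdot dX$ and the vector field
\[
V=\mathcal F_p\cdot\partial_X+(p\cdot\mathcal F_p-\mathcal F)\,\partial_\psi-(\mathcal F_X+\mathcal F_\psi\,p)\cdot\partial_p
\]
satisfy $\vartheta(V)=-\mathcal F$ and $\mathcal L_V\vartheta=-\mathcal F_\psi\,\vartheta$.

At a point of the axis, symmetry forces the $z$- and $\xi$-directions to be orthogonal and the metric on the latter to be $\mu(z)|d\xi|^2$ for some $\mu>0$. Hence $B^2=\mu b^2+O(b^4)$ and $\nabla(B^2)=2\xi\cdot\partial_\xi+O(b^2)$. It follows that $V$ vanishes on the set $\{\xi=0,\psi=0,p=0\}$, which we identify with $A$. Its linearization there is
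\begin{gather*}
\dot z=0,\qquad\dot\xi=2k\xi,\qquad\dot\psi=-2k(k-1)\psi,\\
\dot p_z=-2k(k-1)p_z,\qquad\dot p_\xi=-2k^2p_\xi-2\mu R_{g_0}\xi.
\end{gather*}
Since $k\geq 2$, all eigenvalues transverse to $A$ are real and nonzero. The unstable subspace projects isomorphically onto the $\xi$-directions.

\stepheader{Step 2: A solution near the axis}
As $g_0$ is Euclidean for large $|z|$, we may regard $z$ as a point of a large torus, so that $A$ is compact. It consists of equilibria, so it is $r$-normally hyperbolic for every $r$. The unstable manifold theorem \cite[Theorem 4.1]{HPS} then says that the points whose backward orbits stay near $A$ form a smooth submanifold $W$. It is tangent along $A$ to the sum of $TA$ and the unstable subspace, and the backward orbits in $W$ converge to $A$ exponentially. In particular, $W$ is a graph over a neighborhood of the axis.

Let $\Phi_t$ be the flow of $V$ and let $v$ be tangent to $W$. In the coordinates $(z,\xi)$ on $W$, the derivative of $V$ is $\operatorname{diag}(0,2k)+O(b)$. By Gronwall's inequality, $d\Phi_{-t}(v)$ stays bounded as $t\to\infty$. On the other hand,
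\[
\vartheta(d\Phi_{-t}(v))=\vartheta(v)\exp\int_0^t\mathcal F_\psi\circ\Phi_{-s}\,ds,
\]
and the integrand tends to $2k(k-1)>0$. Hence $\vartheta(v)=0$. So $W$ is the graph of the $1$-jet of a smooth function $\psi_0$ which vanishes on the axis. Since $V$ is tangent to $W$, we have $\mathcal F=-\vartheta(V)=0$ on $W$.

The description of $W$ shows that it is invariant under $O(k+1)$, so $\psi_0$ is symmetric. For large $|z|$ we have $V=2k\xi\cdot\partial_\xi$ along the jet of the zero function, so $\psi_0=0$ there. Thus $\psi_0$ can be regarded as a solution near the axis of $\R^n$.

\stepheader{Step 3: Extension}
Write $Be^{-c\psi_0}=be^w$, where $w$ is smooth near the axis and vanishes for large $|z|$. Let $\chi(b)$ be a cut-off function with values in $[0,1]$, equal to $1$ near $0$ and supported in $[0,b_1]$. A logarithmic cut-off makes both $b_1$ and $\sup|b\chi'|$ as small as we wish. Then $B_1=be^{\chi w}$ satisfies
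\[
b\,\partial_b\log B_1=1+b\chi'w+\chi b\,\partial_bw\geq 1/2.
\]
The function $\psi_1=c^{-1}\log(B/B_1)$ has compact support and equals $\psi_0$ near the axis.
\end{proof}

The next proposition is the concentration step. After a dilation by the factor $\epsilon$, its metrics converge to $\delta$ away from a unit disk in the axis, just as those of \cite{DL} do away from a closed submanifold.

\begin{prop}\label{prop:concentration}
For all small $\epsilon>0$ there is a bounded smooth symmetric function $\Psi_\epsilon$, vanishing near the axis, such that $g_\epsilon=g_1[\Psi_\epsilon]$ has the following properties.
\begin{enumerate}
\item[(i)] $R_{g_\epsilon}\geq 0$ on $\{|X|\leq 5/\epsilon\}$, and $R_{g_\epsilon}=0$ near the axis.
\item[(ii)] The orbit radius satisfies $\partial_bB_\epsilon>0$, and $g_\epsilon=\delta$ where $|z|\geq 1/\epsilon$.
\item[(iii)] The functions $\Psi_\epsilon(X/\epsilon)$ converge smoothly to zero on $\{2\leq|X|\leq 5\}$ as $\epsilon\to 0$.
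\end{enumerate}
\end{prop}

\begin{proof}
The function $\log(B_1/b)$ has bounded gradient, and $|db|_{g_1}$ is bounded away from zero. After decreasing $b_0$, we therefore have
\begin{equation}\label{eq:near-axis}
\langle d\log B_1,db\rangle_{g_1}\geq\frac{|db|_{g_1}^2}{2b}\qquad\text{for }0<b\leq b_0.
\end{equation}
Choose $L>b_0$ such that $g_1=\delta$ outside $\{|z|\leq L,\ b\leq L\}$, and choose $\Lambda>0$ with
\[
k(k-1)(e^{2\Lambda}-1)\geq\sup B_1^2|R_{g_1}|.
\]
Since $\int_0^{b_0}db/b=\infty$, there is a smooth function $f\colon[0,\infty)\to[0,\Lambda]$ such that
\begin{itemize}
\item $f=0$ near $0$, and $0\leq bf'\leq 1/4$ on $[0,b_0]$,
\item $f=\Lambda$ on $[b_0,L]$,
\item $-\frac14\min(f,1)\leq bf'\leq 0$ on $[L,\infty)$,
\item $f(b)=Cb^{-\alpha}$ for large $b$, for some $C>0$ and some small $\alpha>0$.
\end{itemize}
Let $\zeta\colon\R^m\to[0,1]$ be smooth, equal to $1$ near the origin, and supported in the unit ball. Set
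\[
\Psi_\epsilon(X)=\zeta(\epsilon z)^2f(b),
\]
where $\epsilon$ is so small that $\zeta(\epsilon z)=1$ for $|z|\leq 2L$.

We have $b\,\partial_b\log B_\epsilon\geq 1/2-c/4>0$, which gives (ii). On the part of $\{2\leq|X|\leq 5\}$ where $\zeta(z)\neq 0$ we have $b\geq 1$. So for small $\epsilon$ we have $\Psi_\epsilon(X/\epsilon)=C\epsilon^\alpha\zeta(z)^2b^{-\alpha}$ there, which gives (iii).

For (i) write $\Psi=\Psi_\epsilon$. By \eqref{eq:curvature}, off the axis $R_{g_\epsilon}$ has the sign of
\[
\mathcal S=B_1^2R_{g_1}+k(k-1)(e^{2\Psi}-1)+kB_1^2\langle 2\,d\log B_1-c\,d\Psi,d\Psi\rangle_{g_1}.
\]
If $|z|\leq L$ and $b\leq b_0$, the first term vanishes, the second is nonnegative, and the third is nonnegative by \eqref{eq:near-axis}. If $|z|\leq L$ and $b_0\leq b\leq L$, then $\Psi=\Lambda$ and $\mathcal S\geq 0$ by the choice of $\Lambda$.

At all other points $g_1=\delta$. The quantity $t=b\,\partial_b\Psi$ satisfies $|t|\leq 1/4$ and $t\geq-\Psi/4$, so $2t-ct^2\geq-\Psi$. Hence
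\begin{align*}
\mathcal S/k&=(k-1)(e^{2\Psi}-1)+2t-ct^2-cb^2|D_z\Psi|^2\\
&\geq\left(2k-3-4\epsilon^2b^2f(b)\sup|D\zeta|^2\right)\Psi.
\end{align*}
Since $f$ is bounded and tends to zero at infinity, $\sup_{b\leq 5/\epsilon}\epsilon^2b^2f(b)\to 0$ as $\epsilon\to 0$. The axis has codimension at least three, so $2k-3\geq 1$, and $\mathcal S\geq 0$ for small $\epsilon$. Finally, $g_\epsilon=g_1$ near the axis.
\end{proof}

\section{Scalar flat metrics with a given trapped region}\label{sec:vacuum}

In this section we prove Theorem~\ref{thm:transfer}. We begin by removing the scalar curvature of $g_\epsilon$ when $k=3$. Lowering scalar curvature by a $C^0$-small change of metric goes back to Lohkamp \cite{Lohkamp}, and the imitation of matter by rapid oscillations is familiar from Burnett \cite{Burnett}. Our oscillation is a spiral as in Nash \cite{Nash}. It leaves a smoothly small error, which we remove exactly by solving a first order equation.

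\begin{prop}\label{prop:vacuum}
Let $k=3$ and fix $\epsilon$ as in Proposition~\ref{prop:concentration}. There are numbers $\lambda_j$ and smooth symmetric functions $\psi_j$, $\beta_j$ on $\{|X|\leq 5/\epsilon\}$, which vanish on a fixed neighborhood of the axis and converge smoothly to zero, such that $g_\epsilon[\psi_j,\beta_j,\lambda_j|X|]$ is scalar flat on $\{|X|\leq 4/\epsilon\}$.
\end{prop}

\begin{proof}
Write $R=R_{g_\epsilon}$, $B=B_\epsilon$ and $r=|X|$, and take all norms in $g_\epsilon$. Choose a symmetric cut-off function $\chi$ with compact support in $\{b>0,\ r<5/\epsilon\}$ which equals $1$ on $\supp R\cap\{r\leq 4/\epsilon\}$. Set
\[
\beta_j=\frac{\chi}{\lambda_j|dr|}\sqrt{\frac{R+1/j}{8}},\qquad
\mathcal E_j=2|d\beta_j|^2+2\lambda_j^2\sinh^2(2\beta_j)|dr|^2.
\]
For fixed $j$, letting $\lambda_j\to\infty$ gives $\beta_j\to 0$ and $\mathcal E_j\to\chi^2(R+1/j)$ smoothly. So we can choose the $\lambda_j$ such that $\beta_j\to 0$ and $\mathcal E_j\to\chi^2R$ smoothly as $j\to\infty$.

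Since $\chi^2R=R$ for $r\leq 4/\epsilon$, it suffices by \eqref{eq:curvature} to solve
\begin{equation}\label{eq:HJ}
6\langle d\log B,d\psi\rangle-3c|d\psi|^2+B^{-2}\left(\mathfrak r(\beta_j)e^{2\psi}-6\right)+\chi^2R-\mathcal E_j=0
\end{equation}
on the orbit space. As $j\to\infty$, this equation converges smoothly to
\begin{equation}\label{eq:HJlimit}
6\langle d\log B,d\psi\rangle-3c|d\psi|^2+6B^{-2}(e^{2\psi}-1)=0,
\end{equation}
and the two equations agree outside $\supp\chi$. The function $\psi=0$ solves \eqref{eq:HJlimit}, and its characteristics are the gradient lines of $B$.

Choose $0<t_0<T$ such that $B>2t_0$ on $\supp\chi$ and $B<T$ on $\{r\leq 5/\epsilon\}$. Let $N=\{B=t_0\}$. By Proposition~\ref{prop:concentration}, $B$ has no critical points, $B/b$ is bounded between positive constants, and the gradient lines are vertical for $|z|\geq 1/\epsilon$. So the flow of $\nabla B/|\nabla B|^2$ defines a diffeomorphism
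\begin{equation}\label{eq:flow}
N\times[t_0,T]\to\{t_0\leq B\leq T\}.
\end{equation}

Consider the characteristics of \eqref{eq:HJ} which start on $N$ with $\psi=0$ and $d\psi=0$, parametrized by the value of $B$. Those which start outside a fixed compact subset of $N$ never meet $\supp\chi$, and coincide with those of \eqref{eq:HJlimit}. By smooth dependence for ordinary differential equations, the others exist up to $B=T$ for large $j$, and converge smoothly to those of \eqref{eq:HJlimit}. Their projections thus define a map which preserves the levels, is $C^1$-close to \eqref{eq:flow}, and equals it outside a compact set. For large $j$ this map is a diffeomorphism.

The method of characteristics now gives smooth solutions $\psi_j$ of \eqref{eq:HJ} on $\{t_0\leq B\leq T\}$ which converge smoothly to zero. They vanish where $B\leq 2t_0$, and we extend them by zero to the axis.
\end{proof}

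To attach an end we use the parabolic method of Bartnik \cite{Bartnik}. We need the following case of a theorem of Shi and Tam \cite[Theorem 2.1]{ShiTam}: every smooth positive function on a sphere $\{|X|=r_2\}$ extends to a smooth positive function $U$ on $\{|X|\geq r_2\}$ such that $U^2dr^2+r^2g_{S^{n-1}}$ is scalar flat and asymptotically Euclidean.

\begin{lem}\label{lem:end}
Let $\tilde g$ be a metric on $\R^n$ which equals $\delta$ outside a compact set, and suppose that the spheres $\{|X|=r\}$ with $r\geq r_1$ have positive mean curvature. Let $R_r$ denote their intrinsic scalar curvature. Let $\rho$ be a smooth compactly supported function which equals $R_{\tilde g}$ on a neighborhood of $\{|X|\leq r_1\}$, and which satisfies $\rho\leq R_r$ on these spheres.

Then there is an asymptotically Euclidean metric $g$ with $R_g=\rho$ which equals $\tilde g$ on $\{|X|\leq r_1\}$, and in which these spheres have positive mean curvature. It is invariant under every rotation which preserves $\tilde g$ and $\rho$.
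\end{lem}

\begin{proof}
Following the orthogonal trajectories of the spheres, write $\tilde g=\tilde U^2dr^2+\gamma_r$ for $r\geq r_1$. Let $H_0=\frac12\tr_{\gamma_r}\partial_r\gamma_r$, which is positive. In the metric $g=U^2dr^2+\gamma_r$ the spheres have mean curvature $H_0/U$, and $R_g=\rho$ if and only if
\[
2H_0\,\partial_rU=2U^2\Delta_{\gamma_r}U+\left(2\partial_rH_0+H_0^2+\tfrac14|\partial_r\gamma_r|^2\right)U-(R_r-\rho)U^3;
\]
compare \cite[(1.10)]{ShiTam}. Solve this parabolic equation with $U=\tilde U$ at $r=r_1$. By uniqueness, $U=\tilde U$ for $r$ near $r_1$, and $U$ has the stated invariance.

The cubic term is nonpositive. On any bounded interval, the maximum principle therefore bounds $U$ from above, and then away from zero. By the Krylov--Safonov and Schauder estimates the solution exists for all $r$. For large $r$ we have $\tilde g=\delta$ and $\rho=0$, so by uniqueness $U$ is the solution of Shi and Tam there.
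\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
Choose $r_0$ such that $g_0=g_1=\delta$ for $|X|\geq r_0$, and let $\epsilon<1/r_0$. Fix a cut-off function $\chi_0$ with values in $[0,1]$, equal to $1$ on $[0,3]$ and supported in $[0,4)$. Let $\chi(X)=\chi_0(\epsilon|X|)$, and set
\[
\tilde g=g_1[\chi\Psi_\epsilon],\qquad\rho=\chi R_{g_\epsilon}\geq 0.
\]
By Proposition~\ref{prop:concentration}(iii), after dilation by $\epsilon$ both $\tilde g$ and $g_\epsilon$ converge smoothly to $\delta$ on $\{2\leq|X|\leq 5\}$. We may therefore fix $\epsilon$ so small that $R_r>\rho\geq 0$ for all $r\geq 2/\epsilon$.

If $k=3$, we replace these choices by
\[
\tilde g=g_1\big[\chi(\Psi_\epsilon+\psi_j),\ \chi\beta_j,\ \lambda_j|X|\big],\qquad\rho=0.
\]
The phase $\lambda_j|X|$ is constant on each sphere. Hence, as $j\to\infty$, the metrics induced on the spheres converge in $C^2$ to the previous ones, uniformly for $r\geq 2/\epsilon$. Fix $j$ so large that $R_r>0$ still holds.

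In both cases $\rho=R_{\tilde g}$ on $\{|X|<3/\epsilon\}$, and $\tilde g$ has the form $g_0[\psi,\beta,\theta]$. By Lemma~\ref{lem:area}, all spheres with $r\geq r_0$ have positive mean curvature in $\tilde g$. Lemma~\ref{lem:end} with $r_1=2/\epsilon$ now gives an asymptotically Euclidean metric $g$ with $R_g=\rho$. The last statement of the theorem holds on $\{|X|<2/\epsilon\}$ by Lemma~\ref{lem:area}.

By Lemma~\ref{lem:comparison}, every weakly outer trapped domain for $g$ or $g_0$ lies in $\{|X|<r_0\}$. So the two metrics have the same symmetric weakly outer trapped domains. Both are invariant under $SU(2)$ if $k=3$, and under $SO(k+1)$ otherwise. The invariant sets of these groups are exactly the symmetric sets, so Lemma~\ref{lem:symmetrization} gives $\T(g)=\T(g_0)$.
\end{proof}

\section{The mean curvature of barriers near the singular set}\label{sec:barriers}

We turn to the construction of $g_0$. The goal of this section is Proposition~\ref{prop:barrier}, which provides a function whose level sets have positive mean curvature outside Simon's hypersurface and negative mean curvature inside it.

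Let $k=3$ and write $z=(x,y)\in\R^4\times\R^{n-8}$. Let
\[
Z=\{(0,y):y\in K\},
\]
which we also regard as a subset of the axis in $\R^n$. All derivatives and norms in this section are Euclidean. For a positive function $u(z)$, the hypersurface $\{b=u(z)\}$ is minimal exactly when
\[
\mathcal M(u):=\Delta u-\frac{D^2u(Du,Du)}{1+|Du|^2}-\frac3u
\]
vanishes. We use the following result \cite[Theorem 3.3 and (3.5), (3.6)]{Simon}.

\begin{thm}[Simon]\label{thm:simon}
Let $n\geq 9$ and $\kappa>0$. There are a smooth function $\varrho(y)\geq 0$ with zero set $K$, and a continuous function $u=u(|x|,y)$ which is smooth and positive off $Z$, with the following properties for all $i$ and $j$.
\begin{enumerate}
\item[(a)] $|x|\leq u\leq|x|+C_j\varrho^j$ everywhere, and $u=|x|$ where $|x|\geq 3\varrho/4$.
\item[(b)] Where $|x|<\varrho/2$, we have $\mathcal M(u)=0$, $|Du|\leq 2$ and $|D_yu|\leq\kappa$.
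\item[(c)] Where $|x|>\varrho/4$, we have $|D^i(u-|x|)|\leq C_{i,j}\varrho^j$.
\end{enumerate}
\end{thm}

Our $\varrho$ is the function $h^2$ of \cite{Simon}. For $n=8$ the same statements hold with $u=|x|$ and $\varrho=0$.

We need an estimate for the solutions which do not depend on $y$. These describe the Simons cone and the smooth minimal hypersurfaces on one side of it found in \cite{BDG}. A related estimate is used by Liu \cite{Liu}.

\begin{lem}\label{lem:ode}
Let $v\colon[0,a_0)\to\R$ be $2$-Lipschitz with $v(a)\geq a$. Suppose that $v(|x|)$, as a function on a ball in $\R^4$, is a smooth solution of $\mathcal M=0$ wherever it is positive. Then, wherever $v>0$,
\[
0\leq\frac{vv''}{3(1+v'^2)}\leq\frac{1-v'^2}4.
\]
\end{lem}

\begin{proof}
Put $P=v'^2$ and $Q=vv''/(3(1+P))$. The equation says that $Q=1-vv'/a$.

Suppose first that $v(0)>0$. The equation also reads
\[
\left(\frac{a^3v'}{\sqrt{1+P}}\right)'=\frac{3a^3}{v\sqrt{1+P}},
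\]
so $w=av'/v$ is nonnegative. We have $P=w(1-Q)$, and differentiation gives
\[
aQ'=1-P-(4+3P)Q,\qquad aP'=6w(1+P)Q.
\]
Hence $Y=1-P-4Q$ satisfies
\[
aY'=-4Y+6wQ\,(Y+2Q).
\]
It follows that $(a^4Y)'\geq 6(v'/v)Q\cdot a^4Y$, so $Y\geq 0$. This is the upper bound. It implies
\[
(1-P)'\geq-\tfrac32(v'/v)(1+P)(1-P),
\]
and since $P(0)=0$ we get $P<1$. Then $(a^4Q)'\geq-(3P/a)\,a^4Q$, so $Q\geq 0$.

Suppose next that $v(0)=0$, so that $a\leq v\leq 2a$. We show that $v=a$. Let $r=\sqrt{a^2+v^2}$, and let a dot denote differentiation by arclength along the graph of $v$. The equation gives $(a^3v^3r\dot r)\dot{}=7a^3v^3$. So $J=(av/r^2)^3\,\dot r$ satisfies
\[
\dot J=7a^3v^3r^{-7}(1-\dot r^2)\geq 0.
\]
As $\lambda\to 0$, a subsequence of the functions $v(\lambda a)/\lambda$ converges smoothly on compact subsets of $(0,\infty)$ to a solution for which $J$ is the constant $J(0+)$. This solution has $\dot r^2=1$, so it is a multiple of $a$, and the equation forces it to equal $a$. Hence $J(0+)=1/8$. But $J\leq 1/8$, with equality only where $v=a$. Since $J$ is nondecreasing, $v=a$ everywhere.
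\end{proof}

For the function $u$ of Theorem~\ref{thm:simon} we set, off $Z$,
\[
P=|Du|^2,\qquad Q=\frac{u\,D^2u(Du,Du)}{3P(1+P)},
\]
with $Q=0$ where $P=0$. We write $\|D^2u\|$ for the operator norm of the Hessian.

\begin{lem}\label{lem:shape}
Let $\eta>0$. The function $u$ can be chosen such that, at all points outside $Z$ which are sufficiently close to $Z$,
\[
P\leq 1+\eta,\qquad Q\leq\frac{1-P}4+\eta,\qquad u\,\|D^2u\|\leq 2.
\]
\end{lem}

\begin{proof}
The $x$-component of $Du$ is parallel to $x$, so $D^2|x|(Du,Du)=0$. By (c), as a point with $|x|>\varrho/4$ tends to $Z$ we have $P\to 1$, $Q\to 0$ and $u\|D^2u\|\to 1$. So only points with $|x|\leq\varrho/4$ need to be considered.

Suppose that the lemma is false. For each $i$ let $u_i$ and $\varrho_i$ be given by Theorem~\ref{thm:simon} with $\kappa=1/i$. There are points $(x_i,y_i)\notin Z$, as close to $Z$ as we like, with $|x_i|\leq\varrho_i(y_i)/4$, at which one of the inequalities fails for $u_i$. Let $\lambda_i=u_i(x_i,y_i)$. By (a), and since $D\varrho_i=0$ on $K$, we may assume that
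\[
\lambda_i\leq\tfrac3{10}\varrho_i(y_i),\qquad\varrho_i(y)\geq\tfrac9{10}\varrho_i(y_i)\quad\text{for }|y-y_i|\leq\lambda_i.
\]
By (b), the rescaled functions
\[
v_i(x,y)=\lambda_i^{-1}u_i(\lambda_ix,y_i+\lambda_iy)
\]
solve $\mathcal M=0$ on $\{|x|<3/2,\ |y|<1\}$. They satisfy $v_i\geq|x|$, $|Dv_i|\leq 2$ and $|D_yv_i|\leq 1/i$. They equal $1$ at the points $(x_i/\lambda_i,0)$, and $|x_i|/\lambda_i\leq 1$.

After passing to a subsequence, $x_i/\lambda_i\to x_\infty$, and $v_i$ converges uniformly to a function $v(|x|)$ with $v(|x_\infty|)=1$. By interior elliptic estimates the convergence is smooth where $v>0$. So Lemma~\ref{lem:ode} applies to $v$. It gives $v'^2\leq 1$. It also shows that the numbers $vv''$ and $vv'/a$, which are $v$ times the eigenvalues of the Hessian of $v(|x|)$ in the $x$-directions, lie in $[0,1]$.

Any limit of the unit vectors $Dv_i/|Dv_i|$ at the points $(x_i/\lambda_i,0)$ has $x$-component parallel to $x_\infty$ if $x_\infty\neq 0$. If $x_\infty=0$, the Hessian in the $x$-directions is $v''(0)$ times the identity. In both cases the Hessian of $v(|x|)$ in the limit direction is at most $v''$. Since $P$ and $Q$ are invariant under rescaling, their values at $(x_i,y_i)$ satisfy
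\[
P\to v'^2,\qquad\limsup Q\leq\frac{vv''}{3(1+v'^2)}\leq\frac{1-v'^2}4.
\]
Thus all three inequalities hold for large $i$, a contradiction.
\end{proof}

For a $C^2$ function $F$ and a $C^1$ function $\varphi$ on $\R^n$, define, where $\nabla F\neq 0$,
\[
\mathcal H_\varphi(F)=\Delta F-\frac{\nabla^2F(\nabla F,\nabla F)}{|\nabla F|^2}+\nabla\varphi\cdot\nabla F.
\]
This is a positive multiple of the mean curvature of the level sets of $F$ in the metric $e^{2\varphi/(n-1)}\delta$.

Our barrier is a variant of the subcalibration $|x|^4-|\xi|^4$ of De Philippis and Paolini \cite{DP}. Liu \cite{Liu} has used similar functions for Simon's hypersurfaces. We need strict inequalities, and a metric different from Simon's, so we give a complete proof.

\begin{prop}\label{prop:barrier}
The function $u$ can be chosen such that
\[
F_1=\tfrac27\left(b^{7/2}-u^{7/2}\right)
\]
is $C^2$ on $\R^n$ and the following holds. There is a smooth symmetric function $\varphi_1$, vanishing on $\{F_1=0\}$, such that at each noncritical point of $F_1$ in a neighborhood of $Z$,
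\[
\mathcal H_{\varphi_1}(F_1)=\Theta\,\left(b^{3/2}-u^{3/2}\right)\qquad\text{for some }\Theta\geq\tfrac1{30}.
\]
\end{prop}

\begin{proof}
Choose $u$ as in Lemma~\ref{lem:shape}, with a small $\eta$ to be fixed below. Near $Z$ the first and second derivatives of $u^{7/2}$ are $O(u^{5/2})$ and $O(u^{3/2})$, and $u$ is bounded by a multiple of the distance to $Z$. Hence $u^{7/2}$ is $C^2$ with vanishing $2$-jet on $Z$, and $F_1$ is $C^2$.

\stepheader{Step 1: Factorization}
Consider a noncritical point with $u>0$, and put $s=(b/u)^{3/2}$ and $t=(b/u)^5$. Then
\begin{align*}
|\nabla F_1|^2&=u^5(t+P),\\
\Delta F_1&=u^{3/2}\left(\tfrac{11}2s-u\Delta u-\tfrac52P\right),\\
\nabla^2F_1(\nabla F_1,\nabla F_1)&=u^{13/2}\left(\tfrac52st-3P(1+P)Q-\tfrac52P^2\right).
\end{align*}
Inserting $u\Delta u=3+3PQ+u\mathcal M(u)$, we find
\begin{equation}\label{eq:factorization}
\mathcal H_0(F_1)=\Theta_0\left(b^{3/2}-u^{3/2}\right)-u^{5/2}\mathcal M(u),
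\end{equation}
where
\[
(t+P)\,\Theta_0=3t+\tfrac{11}2P-\left(\tfrac52+3Q\right)P\,\frac{t-1}{s-1}.
\]
The last quotient is to be read as $10/3$ when $s=1$.

\stepheader{Step 2: Positivity}
Since $t=s^{10/3}$, this quotient is the mean value of the convex function $\frac{10}3\sigma^{7/3}$ for $\sigma$ between $1$ and $s$. Hence it is at most $\frac53(1+t^{7/10})$. The weighted inequality of arithmetic and geometric means gives
\[
P\,t^{7/10}\leq\tfrac7{10}P^{5/14}\,t+\tfrac3{10}P^{5/2}.
\]
By Lemma~\ref{lem:shape} we have $\frac52+3Q\leq E$, where $E=\frac14(13-3P)+3\eta>0$. Collecting the coefficients of $t$ and of $P$, we get
\[
\Theta_0\geq\min\left\{3-\tfrac76EP^{5/14},\ \ \tfrac{11}2-\tfrac53E\left(1+\tfrac3{10}P^{3/2}\right)\right\}.
\]
For $\eta=0$ and $0\leq P\leq 1$, both entries are at least $1/12$. For the first, this is because $(13-3P)P^{5/14}$ increases on $[0,1]$ to the value $10$. For the second, put $w=\sqrt P$ and note that
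\[
(13-3P)\left(1+\tfrac3{10}P^{3/2}\right)=13-\tfrac3{10}P(1-w)(10-3w-3w^2)\leq 13.
\]
By continuity we can fix $\eta>0$ such that both entries are at least $1/20$ for $0\leq P\leq 1+\eta$. Then $\Theta_0\geq 1/20$ near $Z$.

\stepheader{Step 3: The conformal factor}
The function $\mathcal M(u)$ vanishes except where $\varrho/2\leq|x|\leq 3\varrho/4$. There $u\geq\varrho/2$. Since $\mathcal M(|x|)=0$, it follows from (c) that all derivatives of $\mathcal M(u)$ are $O(\varrho^j)$ for every $j$ near $Z$. Hence
\[
\tau=\frac{\mathcal M(u)}{2u(1+P)}
\]
and $\tau u^2$ extend to smooth functions of $z$ which vanish to infinite order on $Z$. So $\varphi_1=\tau\,(b^2-u^2)$ is smooth, and where $u>0$,
\[
\nabla\varphi_1\cdot\nabla F_1=u^{5/2}\mathcal M(u)+2\tau\left(b^{7/2}-u^{7/2}\right)-(b^2-u^2)\,u^{5/2}\,D\tau\cdot Du.
\]
The first term cancels the last term of \eqref{eq:factorization}. The other two are $o(1)\,|b^{3/2}-u^{3/2}|$ as the point tends to $Z$. This proves the claim where $u>0$. At points with $u=0$ and $b>0$ we have $\mathcal H_{\varphi_1}(F_1)=3b^{3/2}$.
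\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

It remains to close up the hypersurface $\{F_1=0\}$ and to extend the barriers to infinity. The statement of Theorem~\ref{thm:main} is invariant under dilations, so we assume that $K$ lies in the unit ball.

\begin{prop}\label{prop:model}
There are a symmetric metric $g_0$ on $\R^n$, equal to $\delta$ outside a compact set, and a compact symmetric set $\Sigma$ which agrees with $\{b=u(z)\}$ near $Z$, such that $\Sigma\setminus Z$ is a smooth minimal hypersurface in $g_0$ and $\partial\T(g_0)=\Sigma$.
\end{prop}

\begin{proof}
\stepheader{Step 1: A defining function}
Let $F_2=100(|X|^2-16)$. Let $\chi$ be the product of two nonincreasing cut-off functions with values in $[0,1]$. The first is a function of $|z|$, equal to $1$ for $|z|\leq 2$ and to $0$ for $|z|\geq 3$. The second is a function of $b$, equal to $1$ for $b\leq 5$ and to $0$ for $b\geq 6$. Set
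\[
F=\chi F_1+(1-\chi)F_2,\qquad\Sigma=\{F=0\}.
\]
Then $F$ is a proper symmetric $C^2$ function. For $5\leq b\leq 6$ we have $F_1<900\leq F_2$, so
\[
\partial_bF=\chi\,\partial_bF_1+(1-\chi)\,\partial_bF_2+(F_1-F_2)\,\partial_b\chi>0
\]
whenever $b>0$. On the axis, $F$ vanishes on $Z$ and is negative at all other points with $|z|<4$. For $|z|\geq 3$ we have $F=F_2$.

It follows that $F$ has no critical points in $\{F\geq 0\}\setminus Z$. Each point of $\Sigma\setminus Z$ satisfies either $|z|=4$, or else $b>0$ and $z\notin Z$. So $F$ is smooth near $\Sigma\setminus Z$, which is therefore a smooth hypersurface. Every point of $\Sigma$ is a limit of points where $F<0$ and of points where $F>0$. We also note that $\{F<0\}$ deformation retracts onto $\{b=0,\ |z|<4\}\setminus Z$, as stated in the introduction.

\stepheader{Step 2: The metric near $\Sigma$}
Let $O_1$ be a symmetric neighborhood of $Z$ on which $F=F_1$ and Proposition~\ref{prop:barrier} applies. Let $O_2\supset\Sigma\setminus Z$ be the open set on which $F$ is smooth and $\nabla F\neq 0$. Choose nonnegative symmetric functions $\chi_i\in C_c^\infty(O_i)$ with $\chi_1+\chi_2=1$ near $\Sigma$. For $\Lambda>0$ set
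\[
\varphi_2=\chi_1\varphi_1+\chi_2\left(\hat\varphi+\Lambda F^2\right),\qquad\hat\varphi=-\frac{F\,\mathcal H_0(F)}{|\nabla F|^2}.
\]
Both $\varphi_1$ and $\hat\varphi$ vanish on $\Sigma\setminus Z$ and give $\mathcal H_\varphi(F)=0$ there, within $O_1$ and $O_2$ respectively. So $\mathcal H_{\varphi_2}(F)=0$ on $\Sigma\setminus Z$. The derivative of $\mathcal H_{\varphi_2}(F)$ along the unit normal of $\Sigma\setminus Z$ has the form
\begin{equation}\label{eq:normal-derivative}
\alpha+2\Lambda\chi_2|\nabla F|^3,
\end{equation}
where $\alpha$ is continuous and independent of $\Lambda$.

On $(\Sigma\setminus Z)\cap O_1$, the difference $\hat\varphi-\varphi_1$ vanishes together with its gradient. So at a point of $\Sigma\setminus Z$ where $\chi_2=0$, the functions $\varphi_2$ and $\varphi_1$ have the same $2$-jet, and $\alpha>0$ by Proposition~\ref{prop:barrier}. We can therefore fix $\Lambda$ so large that \eqref{eq:normal-derivative} is positive on the compact set $\Sigma\cap\supp\chi_2$. Near all other points of $\Sigma$ we have $\varphi_2=\varphi_1$. Hence there is a $t_0>0$ such that $\mathcal H_{\varphi_2}(F)$ has the same sign as $F$ at all noncritical points of $\{|F|\leq 3t_0\}$.

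\stepheader{Step 3: The metric outside $\Sigma$}
Choose $T>3t_0$ such that $F=F_2$ and $\varphi_2=0$ on $\{F\geq T\}$. Let $\omega$ be a smooth nondecreasing function which vanishes on $(-\infty,2t_0]$ and is constant on $[T+1,\infty)$. If $\omega'$ is large enough on $[3t_0,T]$, then
\[
\mathcal H_{\varphi_2+\omega(F)}(F)=\mathcal H_{\varphi_2}(F)+\omega'(F)|\nabla F|^2>0\qquad\text{on }\{F>0\}.
\]
Let $\varphi_3$ be the convolution of $\omega(F)$ with a radial mollifier. If the support of the mollifier is small enough, then $\varphi_3=0$ on $\{F\leq t_0\}$, $\varphi_3=\omega(T+1)$ on $\{F\geq T+2\}$, and the strict inequality persists on the compact set in between. Put
\[
\varphi=\varphi_2+\varphi_3-\omega(T+1),\qquad g_0=e^{2\varphi/(n-1)}\delta.
\]
This smooth symmetric metric equals $\delta$ outside a compact set. At noncritical points with $F\geq-t_0$, the mean curvature of the level sets of $F$ in $g_0$ has the same sign as $F$. In particular, $\Sigma\setminus Z$ is minimal.

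\stepheader{Step 4: The trapped region}
Lemma~\ref{lem:comparison} gives $\T(g_0)\subseteq\{F\leq 0\}$. Conversely, let $X$ be a point with $F(X)<0$. The critical points of $F$ in $\{F<0\}$ lie in $A\setminus Z$, and the restriction of $F$ to $A\setminus Z$ is smooth. By Sard's theorem, $F$ has a regular value $t\in(-t_0,0)$ with $t>F(X)$. The boundary of $\{F\leq t\}$ is a compact $C^2$ hypersurface with negative mean curvature. If $\tilde F$ is smooth and sufficiently close to $F$ in $C^2$, then $\{\tilde F\leq t\}$ is a weakly outer trapped domain containing $X$. Thus
\[
\{F<0\}\subseteq\T(g_0)\subseteq\{F\leq 0\},
\]
and Step 1 shows that $\partial\T(g_0)=\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:transfer}, with $k=3$ and $m=n-4$, to the metric of Proposition~\ref{prop:model}. We obtain a scalar flat asymptotically Euclidean metric $g$ with outermost apparent horizon $\Sigma$. The hypersurface $\Sigma\setminus Z$ is smooth and symmetric, so it is minimal in $g$ as well.

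Let $y_0\in K$. By Theorem~\ref{thm:simon}(a),
\[
0\leq u-|x|\leq C_1\varrho(y)\leq C|y-y_0|^2
\]
for $y$ near $y_0$. So the dilations of $\Sigma$ about the corresponding point of $Z$ converge, locally in Hausdorff distance, to $\{|\xi|=|x|\}=\mathbf C\times\R^{n-8}$. At this point $g=g_0$ is a multiple of $\delta$. The limit is not a hyperplane, so the point is singular.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:product}]
Take $k=3$ and $m=d-1\geq 2$, and let
\[
q=9|z|^2+(b^2-1)^2.
\]
The Euclidean Hessian of $q$ has $m$ eigenvalues equal to $18$ and four eigenvalues which are at least $-4$. So its trace on every hyperplane is positive. The map $(z,b)\mapsto(3z,b^2-1)$ identifies $\{q<1\}$ with $D\times S^3$, where $D$ is the unit ball of $\R^d$, and $q$ becomes the squared radius on $D$. After a dilation, we may assume that all coordinate spheres of squared radius at least $1/5$ have positive mean curvature in $\gamma$.

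Choose a symmetric metric which equals $\gamma+g_{S^3}$ on $\{q\leq 2/5\}$ and $\delta$ on $\{q\geq 3/5\}$. Multiply it by $e^{\omega(q)}$, where $\omega$ is nondecreasing, constant on $[0,1/5]$ and zero on $[4/5,\infty)$, and call the result $g_0$. If $\omega'$ is large on $[2/5,3/5]$, the level sets of $q$ in $\{q\geq 1/5\}$ have positive mean curvature at all noncritical points.

The only critical point in this set is the origin. It cannot be a maximum point of $q$ on a smooth domain, because every open half-space contains directions in which the Hessian of $q$ at the origin is positive. By Lemma~\ref{lem:comparison}, all weakly outer trapped domains lie in $\{q<1/5\}$, where $g_0$ is a constant multiple of $\gamma+g_{S^3}$. Lemma~\ref{lem:symmetrization} then gives $\T(g_0)=\T(\gamma)\times S^3$, and we apply Theorem~\ref{thm:transfer}.
\end{proof}

\end{document}
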